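\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\def\Ric{\mathrm{Ric}}
\def\Hess{\mathrm{Hess}}
\def\diam{\mathrm{diam}}
\def\dist{\mathrm{dist}}
\def\dv{\operatorname{div}}
\def\II{\mathrm{II}}
\def\eps{\varepsilon}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\CP{\mathbb{C}\mathbf{P}}
\def\cP{\mathcal P}
\def\cD{\mathcal D}

\title{The Sharp Bonnet--Myers Theorem for K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complete K\"ahler manifold of complex dimension $d\ge2$ with $\Ric\ge 2(d+1)$ has diameter strictly less than $2\arctan\sqrt d$. The constant is optimal in every dimension: it is approached by K\"ahler metrics on the complex quadric. The upper bound follows from a combination of two Bochner formulas, whose relative weight depends on the distance from a point through a Riccati equation. The same argument gives a sharp inradius estimate for K\"ahler manifolds with boundary.
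\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

The theorem of Bonnet and Myers \cite{My} bounds the diameter of a complete $n$-dimensional manifold with $\Ric\ge K>0$ by $\pi\sqrt{(n-1)/K}$. Equality holds only for the round sphere \cite{Ch}. It therefore never holds for a K\"ahler manifold of complex dimension $d\ge2$, and one may ask for the correct constant in this class. We normalize $K=2(d+1)$, the Ricci curvature of $\CP^d$ with holomorphic sectional curvature $4$ and diameter $\pi/2$.

\medskip
Several comparison problems under this hypothesis are solved by $\CP^d$. It has the least first eigenvalue, by Lichnerowicz \cite{Li}, and the largest volume, by Fujita \cite{Fu} and Zhang \cite{Zh}; see also \cite{LMZ}. It also has the largest diameter if the Ricci bound is replaced by a bound on the holomorphic sectional or bisectional curvature \cite{Ts,LW}. Under a Ricci bound this is false, since $(\CP^1)^d$ has larger diameter. Liu \cite{Liu} pointed this out and showed that the Bonnet--Myers constant can be lowered by some amount depending on $d$. Baudoin and Munteanu \cite{BM} obtained an explicit improvement, by a factor of the form $1-c/d$. To the best of our knowledge the optimal constant has not been determined for any $d\ge2$.

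\medskip
Our starting point is the curvature-dimension theory of Assouline \cite{As}, which contains a Bonnet--Myers theorem for Lagrangians. There, a K\"ahler structure improves the Bochner inequality for solutions of the Hamilton--Jacobi equation: a magnetic field equal to $c$ times the K\"ahler form adds $c^2(d+1)/2$ to the Ricci curvature \cite[Section 7.1]{As}. This gives a Brunn--Minkowski inequality in complex hyperbolic space. It requires the K\"ahler form to be exact, however, which excludes closed manifolds. Moreover, the Laplacian comparison with complex space forms fails pointwise under a Ricci bound \cite{Liu2}, so one cannot expect to gain by examining one geodesic at a time. We will obtain the gain on average, by replacing the Hamilton--Jacobi equation with an elliptic one.

\subsection{Main results}

All manifolds are connected, and $\Ric\ge K$ means $\Ric\ge Kg$. Throughout the paper
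$$d\ge2,\qquad n:=2d,\qquad R:=\arctan\sqrt d .$$

\begin{Theorem}[Bonnet--Myers for K\"ahler manifolds]\label{main}
Let $M$ be a complete K\"ahler manifold of complex dimension $d\ge2$ with $\Ric\ge2(d+1)$. Then
$$\diam(M)<2\arctan\sqrt d .$$
\end{Theorem}

\begin{Theorem}[Optimality]\label{sharp}
For every $d\ge2$ and $\eta>0$, the smooth quadric hypersurface in $\CP^{d+1}$ carries a smooth K\"ahler metric with $\Ric\ge2(d+1)$ and diameter greater than $2\arctan\sqrt d-\eta$.
\end{Theorem}

By scaling, the supremum of the diameters of complete K\"ahler manifolds with $\Ric\ge K>0$ is $\sqrt{8(d+1)/K}\,\arctan\sqrt d$, and it is not attained. The table compares the relevant values when $K=2(d+1)$.
$$
\begin{array}{c|cccc}
 & \CP^d & (\CP^1)^d & \text{optimal bound} & \text{Bonnet--Myers}\\ \hline
\text{general } d & \pi/2 & \pi\sqrt{\frac d{2d+2}} & 2\arctan\sqrt d & \pi\sqrt{\frac{2d-1}{2d+2}}\\[4pt]
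d=2 & 1.571 & 1.814 & 1.911 & 2.221
\end{array}
$$
The number $R$ is the radius of the nodal sphere of the first radial eigenfunction $\cos^2r-\frac1{d+1}$ of $\CP^d$. The extremal configuration should be pictured as two balls of radius $R$ in $\CP^d$ glued along their boundaries.

\medskip
The non-strict inequality in Theorem \ref{main} is a case of an estimate for manifolds with boundary. For a hypersurface with unit normal $\nu$ we write
$$\II(X,X'):=\langle\nabla_X\nu,X'\rangle,\qquad H:=\operatorname{tr}\II,\qquad h:=\II(J\nu,J\nu).$$

\begin{Theorem}[K\"ahler bands]\label{band}
Let $\Omega$ be a compact K\"ahler manifold of complex dimension $d$ with $\Ric\ge2(d+1)$, whose smooth boundary is the disjoint union of nonempty closed sets $\partial_-$ and $\partial_+$. Then:
\begin{enumerate}
\item[(i)] $\dist(\partial_-,\partial_+)\le2R$.
\item[(ii)] If $H+h\ge0$ on $\partial_+$ for the outer normal, then $\dist(\partial_-,\partial_+)\le R$.
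\end{enumerate}
\end{Theorem}

Removing a small ball, we deduce that a compact K\"ahler manifold with $\Ric\ge2(d+1)$ and nonempty boundary satisfying $H+h\ge0$ has inradius at most $R$. Equality holds for the ball of radius $R$ in $\CP^d$, since on a sphere of radius $r$ in that space $H+h=2(d\cot r-\tan r)$.

\subsection{On the proofs}

On a K\"ahler manifold, Bochner's formula is the sum of two identities, one for the Hermitian part of the Hessian and one for the anti-Hermitian part. Only the second involves curvature. This splitting underlies Lichnerowicz's estimate, and it was exploited by Munteanu \cite{Mu} and in \cite{Liu,BM}.

\medskip
We apply these identities to a solution of $\Delta f=b(r)|\nabla f|$, where $r$ is a distance function. Equations of this type were introduced by Hirsch, Kazaras and Khuri \cite{HKK}. They were used in \cite{HKKZ} to prove Riemannian band inequalities, including the classical Bonnet--Myers theorem. The use of a function of the distance which blows up at both ends of a band goes back to Gromov \cite{Gr}. The new ingredient is a weight $\theta(r)$ on the Hermitian identity. It passes from $1$ at the ends, where we have the usual Bochner formula, to $0$ in the middle, where we have that of Lichnerowicz. The function $r$ is differentiated only once, so the cut locus plays no role.

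\medskip
The metrics in Theorem \ref{sharp} lie on Aubin's continuity path, at a small time and for a very degenerate reference metric. We bound their diameters from below using the moment map of a circle action, whose distribution is known exactly.

\medskip
Section \ref{bochner} contains the two identities and Section \ref{model} constructs the weights. Theorems \ref{band} and \ref{main} are proved in Section \ref{upper}. Theorem \ref{sharp} is proved in Section \ref{examples}, which is independent of the preceding sections.

\section{Bochner formulas on K\"ahler manifolds}\label{bochner}

We identify symmetric bilinear forms with endomorphisms, use the Frobenius norm, and set
$$\beta:=\frac{d-1}d\in\Big[\frac12,1\Big),\qquad\text{so that}\qquad\frac1n=\frac{1-\beta}2 .$$
Let $f\in W^{3,p}_{\rm loc}$ with $p>n$, and let $S=\Hess f$. The tensors $S^\pm:=\frac12(S\mp JSJ)$ are orthogonal; $S^+$ commutes with $J$ and has trace $\Delta f$, while $S^-$ anticommutes with $J$ and is traceless. Define
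$$V^\pm:=\tfrac12(\Delta f)\nabla f-S^\pm\nabla f .$$

\begin{lemma}\label{divlemma}
Almost everywhere,
$$\dv V^+=\tfrac12(\Delta f)^2-|S^+|^2,\qquad \dv V^-=\tfrac12(\Delta f)^2-|S^-|^2-\Ric(\nabla f,\nabla f).$$
If $f$ is constant on a hypersurface with unit normal $\nu$, and $\nabla f=|\nabla f|\nu$ there, then
\begin{equation}\label{flux}
\langle V^\pm,\nu\rangle=\tfrac12|\nabla f|^2(H\mp h).
\end{equation}
\end{lemma}

\begin{proof}
In complex coordinates $S^+$ has components $f_{i\bar j}$. Since $i\partial\bar\partial f$ is closed, $\nabla_kf_{i\bar j}=\nabla_if_{k\bar j}$, and contraction gives $\dv S^+=\frac12\nabla\Delta f$. Subtracting this from the Ricci identity $\dv S=\nabla\Delta f+\Ric\,\nabla f$, we get $\dv S^-=\frac12\nabla\Delta f+\Ric\,\nabla f$. The first two formulas follow.

On the hypersurface, the tangential part of $S$ is $|\nabla f|\II$. Hence $\Delta f=S(\nu,\nu)+|\nabla f|H$ and $2S^\pm(\nu,\nu)=S(\nu,\nu)\pm|\nabla f|h$, which gives \eqref{flux}.
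\end{proof}

\begin{lemma}\label{square}
Let $\nu$ be a unit vector, let $a\in\RR$ and $\theta>0$, and let $\xi$ be a vector whose component orthogonal to $\nu$ and $J\nu$ is $\xi^\perp$.
\begin{enumerate}
\item[(i)] For symmetric $N$ anticommuting with $J$,
$$aN(\nu,\nu)-|N|^2=\frac{a^2}8-|N-N_*|^2,\qquad N_*:=\frac a4(\nu\otimes\nu-J\nu\otimes J\nu).$$
\item[(ii)] For symmetric traceless $P$ commuting with $J$,
$$P(\nu,\xi)-\theta|P|^2=\frac{\beta\langle\xi,\nu\rangle^2}{8\theta}+\frac{|\xi^\perp|^2}{16\theta}-\theta|P-P_*|^2,$$
where $P_*$ is a tensor of the same type with $P_*(\nu,\nu)=\beta\langle\xi,\nu\rangle/(4\theta)$ and $|P_*|\le|\xi|/\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we complete a square, so it suffices to find the maximum and the maximizer. For (i), use $N(J\nu,J\nu)=-N(\nu,\nu)$. For (ii), write $P\nu=p\nu+v$ with $v\perp\nu,J\nu$. Then $PJ\nu=pJ\nu+Jv$, and the trace of $P$ on $\{\nu,J\nu\}^\perp$ is $-2p$. Thus
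$$|P|^2\ge2p^2+\frac{4p^2}{n-2}+4|v|^2=\frac{2p^2}\beta+4|v|^2,$$
and equality can be achieved for any $p,v$. Now maximize $p\langle\xi,\nu\rangle+\langle v,\xi^\perp\rangle-\theta|P|^2$. The maximum equals $\theta|P_*|^2$, which gives the last bound.
\end{proof}

\section{The model functions}\label{model}

For $0<t\le R$ put
$$T:=\tan t,\qquad U:=d\cot t,\qquad\text{so that}\qquad TU=d,\quad T^2\le d .$$
Given a function $\theta(t)$, define
\begin{equation}\label{defs}
B:=1+\beta\theta,\qquad a:=T-BU,\qquad b:=\frac{(4-B)U-3T}2,\qquad\Gamma:=\frac1{\cos^2t}+\frac{dB}{\sin^2t}.
\end{equation}
We take $\theta$ to be the solution of the Riccati equation
\begin{equation}\label{riccati}
\theta'=(1-\theta)a+4\theta T=a+\theta(3T+BU),\qquad\theta(R)=0 .
\end{equation}
At $t=R$ we have $T=U=\sqrt d$, so $a=b=\theta'=0$ and $\Gamma=2(d+1)$. Differentiating \eqref{defs} and \eqref{riccati} gives
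\begin{equation}\label{second}
a'=\Gamma-\beta U\theta',\qquad\theta''=(1-\theta)\Gamma+\frac{4\theta}{\cos^2t}+L\theta',\qquad L:=3T+(1-\beta+2\beta\theta)U .
\end{equation}

\begin{lemma}\label{odelemma}
The solution exists on $(0,R]$ and has the following properties.
\begin{enumerate}
\item[(i)] $0<\theta<1$ and $\theta'<0$ on $(0,R)$.
\item[(ii)] $(\theta')^2\le4\theta\Gamma$.
\item[(iii)] As $t\to0$, we have $1-\theta=O(t^2)$, $\theta'=O(t)$ and
$$a=-\frac{n-1}t+O(t),\qquad b=\frac{n+1}{2t}+O(t).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $\theta''(R)>0$, there is a maximal interval $(t_0,R)$ on which $\theta'<0$. There $\theta>0$, and $\theta<1$ because $\theta=1$ would force $\theta'=4T>0$. If $t_0>0$, then the solution extends past $t_0$ and $\theta'(t_0)=0$. By \eqref{second}, $\theta''(t_0)>0$, so $\theta'>0$ just to the right of $t_0$. This is a contradiction.

(ii) From $T^2\le d$ we get $\Gamma\ge2/\cos^2t$. Hence $\theta''\le2\Gamma+L\theta'$. As $B/\sin^2t$ is decreasing, we also have $\Gamma'\le2T/\cos^2t\le T\Gamma$. Let $Z:=(\theta')^2-4\theta\Gamma$. Using $\theta'\le0$ and $L\ge3T$,
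$$Z'=2\theta'\theta''-4\theta'\Gamma-4\theta\Gamma'\ge2L(\theta')^2-4T\theta\Gamma\ge2LZ .$$
Since $Z(R)=0$, it follows that $Z\le0$ on $(0,R]$.

(iii) The function $\chi:=1-\theta$ has a limit at $0$. This limit is zero, for otherwise $\theta'$ would not be integrable, by \eqref{riccati}. Consequently $ta\to-(n-1)\le-3$, and for small $t$,
$$\chi'=-a\chi-4\theta T\ge\frac{5\chi}{2t}-5t .$$
Integrating $(t^{-5/2}\chi)'\ge-5t^{-3/2}$ from $t$ to a fixed small number gives $\chi=O(t^2)$. The other assertions follow from \eqref{defs} and \eqref{riccati}.
\end{proof}

Extend the functions to $(0,2R)$ by
$$\theta(2R-t)=\theta(t),\qquad a(2R-t)=-a(t),\qquad b(2R-t)=-b(t).$$
The extensions are $C^1$, with $a\to-\infty$ at $0$ and $a\to+\infty$ at $2R$. For $t\ne R$ and $c\in[-1,1]$ set
\begin{align*}
\cP_t(c):={}&a'c-2(d+1)+\frac{a^2}8+\frac{(1+\beta\theta)b^2}2+\frac b2\big((3-\beta)a+\beta\theta'c\big)\\
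&+\frac{\beta(a-\theta'c)^2}{8\theta}+\frac{(\theta')^2(1-c^2)}{16\theta}.
\end{align*}

\begin{lemma}\label{Plemma}
For all such $t$ and $c$, we have $\cP_t(c)\le-(1-c)$.
\end{lemma}

\begin{proof}
Since $\cP_{2R-t}=\cP_t$, we may assume $t<R$. We first show that $\cP_t(1)=0$. By \eqref{riccati},
$$(3-\beta)a+\beta\theta'=3a+(B-1)(3T+BU)=-2Bb .$$
Therefore
$$\cP_t(1)=a'-2(d+1)+\frac18\Big[(T-BU)^2+(B-1)(3T+BU)^2-B\big((4-B)U-3T\big)^2\Big].$$
Expanding and using $TU=d$, the last term equals $-T^2+2dB-B(2-B)U^2$. On the other hand, $\Gamma=1+T^2+Bd+(1-\beta)BU^2$, so by \eqref{second} and \eqref{riccati},
\begin{align*}
a'&=\Gamma-\beta U(T-BU)-(B-1)U(3T+BU)\\
&=2(d+1)+T^2-2dB+B(2-B)U^2 .
\end{align*}
Thus $\cP_t(1)=0$.

The coefficient of $c^2$ in $\cP_t$ is $(2\beta-1)(\theta')^2/(16\theta)\ge0$. Hence $\cP_t(c)\le-G(1-c)$, where $G$ is the coefficient of $c$:
$$G=a'+\frac{\beta\theta'}4\Big(2b-\frac a\theta\Big).$$
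Equation \eqref{riccati} gives $2b-a/\theta=4U-\theta'/\theta$. By \eqref{second} and Lemma \ref{odelemma}(ii),
$$G=\Gamma-\frac{\beta(\theta')^2}{4\theta}\ge(1-\beta)\Gamma=\frac\Gamma d\ge1 .\qedhere$$
\end{proof}

\section{Diameter bounds}\label{upper}

\subsection{A pointwise inequality}

Let $\Omega$ be as in Theorem \ref{band}, and let $r:\Omega\to(0,2R)$ be a $1$-Lipschitz function. Consider the boundary value problem
\begin{equation}\label{pde}
\Delta f=b(r)|\nabla f|,\qquad f|_{\partial_-}=0,\qquad f|_{\partial_+}=1 .
\end{equation}
It has a solution. Indeed, for $\lambda\in[0,1]$ a solution of $\Delta f=\lambda b(r)|\nabla f|$ solves a linear equation with uniformly bounded drift. So $0\le f\le1$ and there are uniform $W^{2,p}$ bounds, and the Leray--Schauder theorem applies \cite[Chapters 9 and 11]{GT}. The right hand side of \eqref{pde} is then H\"older continuous, so $f\in C^{2,\alpha}(\Omega)$. It is therefore Lipschitz, and $f\in W^{3,p}(\Omega)$ for all $p<\infty$.

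Write $m:=|\nabla f|$ and define the $W^{1,p}$ vector field
$$Y:=V^-+\theta(r)V^++a(r)\,m\nabla f .$$
Let $\nu$ be the inner normal on $\partial_-$ and the outer normal on $\partial_+$. There $\nabla f=m\nu$, and by \eqref{flux},
\begin{equation}\label{Yflux}
\langle Y,\nu\rangle=m^2\Big(\frac{H+h}2+\theta\,\frac{H-h}2+a\Big).
\end{equation}

At a point where $m>0$ and $r$ is differentiable, put
$$\nu:=\frac{\nabla f}m,\qquad c:=\langle\nabla r,\nu\rangle,\qquad \frac Sm=\frac bn\,g+P+N,$$
where $N=S^-/m$ and $P$ is the traceless part of $S^+/m$. If also $r\ne R$, let $N_*,P_*$ be given by Lemma \ref{square} with $\xi:=a\nu-\theta'\nabla r$, and set
$$\cD:=m^2\big(|N-N_*|^2+\theta|P-P_*|^2+1-c\big)\ge0 .$$
At all other points set $\cD:=0$.

\begin{proposition}\label{pointwise}
Almost everywhere in $\Omega$,
$$\dv Y\le2(d+1)m^2-\Ric(\nabla f,\nabla f)-\cD .$$
\end{proposition}

\begin{proof}
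Almost everywhere on $\{m=0\}$ we have $S=0$, and both sides vanish. Where $m>0$, Lemma \ref{divlemma} and the identity $\dv(m\nabla f)=m\Delta f+mS(\nu,\nu)$ give
\begin{align*}
\frac{\dv Y}{m^2}={}&\frac{1+\theta}2b^2-|N|^2-\theta\Big(\frac{b^2}n+|P|^2\Big)-\Ric(\nu,\nu)\\
&+a\Big(b+\frac bn+P(\nu,\nu)+N(\nu,\nu)\Big)+\theta'\Big(\frac{bc}2-\frac{bc}n-P(\nu,\nabla r)\Big)+a'c .
\end{align*}
If $r=R$, then $\theta=\theta'=a=b=0$ and $a'=2(d+1)$, and the claim follows from $c\le1$. Otherwise, apply Lemma \ref{square}, noting that $\langle\xi,\nu\rangle=a-\theta'c$ and $|\xi^\perp|^2\le(\theta')^2(1-c^2)$. We obtain
$$\frac{\dv Y}{m^2}\le\cP_r(c)+2(d+1)-\Ric(\nu,\nu)-|N-N_*|^2-\theta|P-P_*|^2 .$$
Lemma \ref{Plemma} completes the proof.
\end{proof}

\subsection{Bands}

\begin{proof}[Proof of Theorem \ref{band}]
(i) Suppose that $\dist(\partial_-,\partial_+)>2R$. After shrinking the metric slightly, this remains true and $\Ric>2(d+1)$. For small $t_0>0$ let
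$$r:=\min\big\{2R-t_0,\ \max\{t_0,\dist(\cdot,\partial_-)\}\big\},$$
so that $r=t_0$ on $\partial_-$ and $r=2R-t_0$ on $\partial_+$. The functions $H$ and $h$ are bounded, $0\le\theta\le1$, and $a(t_0)\to-\infty$ as $t_0\to0$. Hence for small $t_0$, the quantity \eqref{Yflux} is nonpositive on $\partial_-$ and nonnegative on $\partial_+$. The outward flux of $Y$ is thus nonnegative. But $f$ is not constant, so Proposition \ref{pointwise} gives $\int_\Omega\dv Y<0$. This is a contradiction.

(ii) Suppose that $\dist(\partial_-,\partial_+)>R$, and repeat the argument with
$$r:=\min\big\{R,\ \max\{t_0,\dist(\cdot,\partial_-)\}\big\}.$$
On $\partial_+$ we now have $\theta=a=0$, so \eqref{Yflux} equals $m^2(H+h)/2\ge0$.
\end{proof}

\subsection{The bound is not attained}

\begin{proof}[Proof of Theorem \ref{main}]
By the classical theorem $M$ is compact. Choose $p,q\in M$ realizing the diameter, and for small $\delta$ let
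$$\Omega:=M\setminus\big(B(p,\delta)\cup B(q,\delta)\big),\qquad\partial_-:=\partial B(p,\delta),\qquad\partial_+:=\partial B(q,\delta).$$
Theorem \ref{band}(i) gives $\dist(p,q)-2\delta\le2R$, so $\diam(M)\le2R$.

Assume that equality holds. Let $r:=\min\{\dist(p,\cdot),2R-\delta\}$ and let $f=f_\delta$ solve \eqref{pde}. Constants $C$ below do not depend on $\delta$. On $\partial_-$ we have $r=\delta$, $H=(n-1)/\delta+O(\delta)$ and $h=O(1/\delta)$. By Lemma \ref{odelemma}(iii), the expression in parentheses in \eqref{Yflux} is $O(\delta)$. The same is true on $\partial_+$, where $r=2R-\delta$. Proposition \ref{pointwise} therefore yields
\begin{equation}\label{deficit}
\int_\Omega\cD\le C\delta\int_{\partial\Omega}m^2 .
\end{equation}

We next estimate the right hand side. Let $\sigma:=S(\nu,\nu)/m$ and
$$\sigma_*:=\frac bn+P_*(\nu,\nu)+N_*(\nu,\nu)=\frac bn+\frac{\beta(a-\theta'c)}{4\theta}+\frac a4 .$$
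By Lemma \ref{odelemma}(iii), $b+\sigma_*=2/r+O(r)$ as $r\to0$, uniformly in $c$. Fix $t_1<R/2$ such that $b+\sigma_*\ge2$ for $r\le t_1$. By symmetry, $b+\sigma_*\le-2$ for $r\ge2R-t_1$. Let $k$ be a Lipschitz function equal to $-1$ on $(0,t_1]$, to $0$ on $[2t_1,2R-2t_1]$, and to $1$ on $[2R-t_1,2R)$. Where $k(r)\ne0$, the weight $\theta$ is bounded away from zero, so $m^2(\sigma-\sigma_*)^2\le C\cD$. Thus
$$\dv\big(k(r)m\nabla f\big)=m^2\big(k(b+\sigma)+k'c\big)$$
is at most $Cm^2+C\cD$ on the compact set $A:=\{t_1\le\dist(p,\cdot)\le2R-t_1\}$, and at most $-m^2+C\cD$ outside it. Integration gives
$$\int_{\partial\Omega}m^2+\int_{\Omega\setminus A}m^2\le C\int_\Omega\cD+C\int_Am^2 .$$
Together with \eqref{deficit}, this shows that for small $\delta$ we can multiply $f_\delta$ by a positive constant so that
$$\int_Am^2=1,\qquad\int_\Omega m^2\le C,\qquad\int_\Omega\cD\le C\delta .$$

By interior estimates, along a sequence $\delta\to0$ the gradients $\nabla f_\delta$ converge in $C^1_{\rm loc}$ on $\{0<\dist(p,\cdot)<2R\}$ to a $C^1$ vector field $X$ with $\int_A|X|^2=1$. Now write $r=\dist(p,\cdot)$, whose level sets have measure zero, and $\nu=X/|X|$. Since $\int\cD\to0$, on the open set $\{X\ne0\}$ we have $\nabla r=\nu$ and, for $r\ne R$,
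$$\frac{\nabla X}{|X|}=\frac bn\,g+P_*+N_*\qquad\text{with }\xi=(a-\theta')\nu .$$
By \eqref{riccati}, $(a-\theta')/\theta=-(3T+BU)$ for $r<R$. Hence the right hand side is bounded on $A$, and $X$ does not vanish along any integral curve of $\pm\nu$ while the curve stays in $A$. Along such a curve $r$ changes at unit rate. So some integral curve crosses $\{r=R\}$ at a point where $X\ne0$.

For $r<R$, formulas \eqref{defs} give
$$\frac{\langle\nabla_{J\nu}X,J\nu\rangle}{|X|}=\frac bn-\frac\beta4(3T+BU)-\frac a4=\cot r-\tan r .$$
This tends to $(1-d)/\sqrt d\ne0$ as $r$ increases to $R$. By symmetry the limit from the other side is $(d-1)/\sqrt d$. This contradicts the continuity of $\nabla X$.
\end{proof}

\section{Examples: metrics on the quadric}\label{examples}

In this section we prove Theorem \ref{sharp}. It is convenient to normalize $\Ric\ge1$, so our goal is a sequence of metrics whose diameters have lower limit at least $2R\sqrt{2(d+1)}$. Constants $C$ do not depend on the small parameter $\eps$ introduced below.

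\subsection{The metrics}

Let $F(z):=z_1^2+\dots+z_d^2$ and
$$Q:=\{[x:y:z]\in\CP^{d+1}\mid xy=F(z)\}.$$
The chart $\{x=1\}$ is a copy of $\CC^d$ of full measure, and $K_Q^{-1}=\mathcal O(d)$. The circle action $z\mapsto e^{i\alpha}z$ extends to $Q$. So does the involution $\iota(z)=z/F(z)$, which exchanges $x$ and $y$. For small $\eps>0$ put
$$\delta:=e^{-1/\eps^2},\qquad u(z):=\log\big(|z|^2+\delta(1+|F(z)|^2)\big).$$
Then $\omega_0:=i\partial\bar\partial u$ extends to a K\"ahler form on $Q$, invariant under the circle and under $\iota$, and $d\cdot\omega_0\in2\pi c_1(Q)$.

We use the following fact \cite{BaM,Sz}. On a Fano manifold admitting a K\"ahler--Einstein metric, for every K\"ahler form $\omega'\in2\pi c_1$ and every $t\in(0,1)$ there is a unique K\"ahler form $\omega_t$ with $\Ric(\omega_t)=t\omega_t+(1-t)\omega'$. The quadric is K\"ahler--Einstein, being an irreducible Hermitian symmetric space or $\CP^1\times\CP^1$. Taking $\omega'=d\cdot\omega_0$, $t=\eps/d$ and $\omega=t\omega_t$, we obtain a K\"ahler form $\omega$ with
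\begin{equation}\label{aubin}
\Ric(\omega)=\omega+(d-\eps)\omega_0\ge\omega .
\end{equation}
By uniqueness, $\omega=i\partial\bar\partial v$ on $\CC^d$, where $v=\eps u+\varphi$ and $\varphi\in C^\infty(Q)$ is invariant under the circle and under $\iota$. Equation \eqref{aubin} says that the volume form of $\omega$ is a constant multiple of $e^{-v-(d-\eps)u}$ times Lebesgue measure.

Introduce coordinates $s:=\eps\log|z|^2\in\RR$ and $\zeta:=z/|z|$, and let $d\zeta$ be the uniform probability measure on the unit sphere. Put $w:=v-s$. The normalized volume measure of $\omega$ is
\begin{equation}\label{mu}
d\mu=\mathcal Z^{-1}e^{-w}\varrho\,ds\,d\zeta,\qquad\varrho:=\big(|z|^2e^{-u}\big)^{d-\eps}\le1,
\end{equation}
where $\mathcal Z$ is a normalizing constant. Since $v$ is plurisubharmonic and circle-invariant, it is convex in $s$. Its behavior at $0$ and at infinity shows that $0\le\partial_sv\le2$. Thus $w$ is convex in $s$, and
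$$\tau:=\partial_sw=\tau_0+\partial_s\varphi\in[-1,1],\qquad\text{where}\qquad\tau_0:=\delta(|F|^2-1)e^{-u}.$$
The function $\tau$ is smooth on $Q$, is odd under $\iota$, and is a multiple of a moment map for the circle action. In the metric of $\omega$ we have $|\partial_s|^2=\frac12\partial_s^2v$, whence
\begin{equation}\label{tau}
\nabla\tau=2\partial_s,\qquad|\nabla\tau|^2=2\partial_s\tau,\qquad\Delta\tau=-2\tau-\frac{2(d-\eps)}\eps\,\tau_0 .
\end{equation}
The last formula is the divergence of $2\partial_s$, computed from \eqref{mu}. Since $|F|\le|z|^2$, we have $|\tau_0|\le1$ everywhere, and
\begin{equation}\label{bulk}
|\tau_0|\le\sqrt\delta,\qquad\varrho\ge(1+2\sqrt\delta)^{-d}\qquad\text{for }|s|\le\frac1{2\eps}.
\end{equation}

The fixed points of the circle are $[1:0:0]$, $[0:1:0]$ and $\{x=y=0\}$, where $\tau=-1$, $1$ and $0$ respectively. At the first point all weights equal $1$. So for $-1<\tau<0$ the reduced space is $\CP^{d-1}$, and by the Duistermaat--Heckman theorem \cite{DH} its symplectic class is proportional to $1+\tau$. Using $\iota$, we conclude that for every $\eps$ the law of $\tau$ under $\mu$ has density
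\begin{equation}\label{law}
p(\tau)=\frac d2(1-|\tau|)^{d-1},\qquad-1<\tau<1 .
\end{equation}

\subsection{The limiting potential}

Let $W(s):=\max_\zeta w(s,\zeta)$, a convex $1$-Lipschitz function. Add a constant to $\varphi$ so that $W(0)=0$.

\begin{lemma}\label{sphere}
For every $s\in\RR$, we have $\int\exp\big(\frac{W(s)-w(s,\zeta)}{7\eps}\big)d\zeta\le C$.
\end{lemma}

\begin{proof}
Let $\lambda:=e^{s/(2\eps)}$ and $\psi(z):=\big(v(\lambda z)-W(s)-s\big)/\eps$. This function is plurisubharmonic and nondecreasing along rays. It vanishes at some point $z_0$ of the unit sphere, and $\psi\le4\log^+|z|$ because $\partial_sv\le2$. So $\psi<7$ on $B(z_0,4)$.

By \cite[Proposition 4.4.5]{Ho}, a plurisubharmonic function which is less than $1$ on a ball and vanishes at its center has the average of its negative exponential over the half ball bounded by a dimensional constant. Thus $e^{-\psi/7}$ has bounded integral over $B(z_0,2)$, which contains the unit ball. Monotonicity along rays transfers the bound to the unit sphere.
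\end{proof}

In particular $e^{W-w}\ge1$ and, by H\"older's inequality, $\int e^{W-w}d\zeta=1+O(\eps)$ uniformly in $s$. Pass to a sequence $\eps\to0$ along which $W$ converges locally uniformly to a convex function $W_\infty$.

\begin{lemma}\label{limit}
The function $e^{-W_\infty}$ is integrable, and $\mu$ converges in total variation to $\mathcal Z_\infty^{-1}e^{-W_\infty}ds\,d\zeta$, where $\mathcal Z_\infty:=\int e^{-W_\infty}ds$. Moreover $\|\Delta\tau+2\tau\|_{L^2(\mu)}\to0$.
\end{lemma}

\begin{proof}
The function $w$ is invariant under $\iota$ and under the circle. Hence, when $F(\zeta)\ne0$, the convex function $w(\cdot,\zeta)$ is symmetric about $s_0:=-\eps\log|F(\zeta)|\ge0$. It follows that
$$\int_{\{\tau\ge1/2\}}e^{-w}ds\le2\int_{s_0}^\infty\tau e^{-w}ds\le2e^{-w(s_0,\zeta)}\le2e^{-w(0,\zeta)}|F(\zeta)|^{-\eps}.$$
By Lemma \ref{sphere} and the Cauchy--Schwarz inequality, the integral of the right hand side over $\zeta$ is bounded. Since $\mu\{\tau\ge1/2\}=2^{-d-1}$ by \eqref{law}, we get $\mathcal Z\le C$. As $w\le W$, it follows from \eqref{bulk} and Fatou's lemma that $e^{-W_\infty}$ is integrable.

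Convexity now gives $W(s)\ge|s|/C-C$ for all small $\eps$ in our sequence. Together with Lemma \ref{sphere} and \eqref{bulk}, this proves the convergence of $\mu$. It also shows that $\mu\{|s|>1/(2\eps)\}\le Ce^{-1/(C\eps)}$. The last assertion then follows from \eqref{tau} and \eqref{bulk}.
\end{proof}

\subsection{The gradient of the moment map}

Define
$$\Theta(\tau):=\frac1{p(\tau)}\int_\tau^1t\,p(t)\,dt=\frac{1-|\tau|}d-\frac{(1-|\tau|)^2}{d+1}.$$

\begin{proposition}\label{gradient}
Along our sequence, $\int\big||\nabla\tau|^2-2\Theta(\tau)\big|\,d\mu\to0$.
\end{proposition}

\begin{proof}
By Lemma \ref{sphere}, $w(s,\cdot)\to W_\infty(s)$ in $L^1(d\zeta)$, locally uniformly in $s$. By convexity, $\tau$ lies between the backward and forward difference quotients of $w$. So $\tau\to W_\infty'(s)$ in measure on $I\times S^{2d-1}$ for every bounded interval $I$.

By Lemma \ref{limit} and \eqref{law}, the monotone function $W_\infty'$ pushes $\mathcal Z_\infty^{-1}e^{-W_\infty}ds$ forward to $p(t)\,dt$. Equating distribution functions shows that $W_\infty'$ is $C^1$ and
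$$p(W_\infty')\,W_\infty''=\frac{e^{-W_\infty}}{\mathcal Z_\infty}=\frac1{\mathcal Z_\infty}\int_s^\infty W_\infty'e^{-W_\infty}=\int_{W_\infty'}^1t\,p(t)\,dt .$$
That is, $W_\infty''=\Theta(W_\infty')$.

Let $E:=|\nabla\tau|^2=2\partial_s\tau$, which is positive on $\CC^d\setminus\{0\}$. By \eqref{tau}, $|\partial_s\log E|\le|\Hess\,\tau|$. By Bochner's formula and Lemma \ref{limit},
$$\int|\Hess\,\tau|^2d\mu\le\int(\Delta\tau)^2d\mu\le C .$$
For bounded $s$ the density \eqref{mu} is bounded below, uniformly in $\eps$. Hence, for $0<\ell<1$, the difference quotient $E_\ell(s,\zeta):=2\big(\tau(s+\ell,\zeta)-\tau(s,\zeta)\big)/\ell$ satisfies
$$\int_I\!\int|\log E_\ell-\log E|\,d\zeta\,ds\le C_I\,\ell .$$
For fixed $\ell$, the function $E_\ell$ converges in measure to $2\big(W_\infty'(s+\ell)-W_\infty'(s)\big)/\ell$. Letting $\ell\to0$, we see that $E\to2W_\infty''$ in measure on $I\times S^{2d-1}$. With Lemma \ref{limit}, this shows that $\mu\{|E-2\Theta(\tau)|>\eta\}\to0$ for each $\eta>0$.

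Since $E\ge0$ and $\Theta$ is bounded, it follows that $\int(2\Theta(\tau)-E)_+\,d\mu\to0$. Finally,
$$\int E\,d\mu=-\int\tau\Delta\tau\,d\mu\longrightarrow2\int_{-1}^1t^2p(t)\,dt=\int2\Theta(\tau)\,d\mu,$$
so the convergence holds in $L^1(\mu)$.
\end{proof}

\subsection{The diameter}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\Lambda(\tau):=\int_0^\tau(2\Theta)^{-1/2}$, an odd function on $[-1,1]$. The substitution $1-\tau=\frac{d+1}d\sin^2t$ gives
$$\Lambda(1)=R\sqrt{2(d+1)} .$$
Fix $0<\eta<1$, and let $\phi$ be the function $\Lambda(\tau)$ on $Q$, truncated at the values $\pm\Lambda(1-\eta)$. By Proposition \ref{gradient},
$$\int\big(|\nabla\phi|^2-1\big)_+\,d\mu\to0 .$$

Let $P_t$ be the heat semigroup of $\omega$. The Ricci curvature is nonnegative and, by \eqref{aubin}, the diameter is uniformly bounded. So the Li--Yau Harnack inequality \cite{LY} bounds the kernel of $P_t$ with respect to $\mu$ by a constant $C_t$ independent of $\eps$. By the Bakry--\'Emery gradient estimate \cite{BGL}, for fixed $t>0$,
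$$|\nabla P_t\phi|^2\le P_t|\nabla\phi|^2\le1+C_t\int\big(|\nabla\phi|^2-1\big)_+\,d\mu=1+o(1).$$
The spectral theorem gives $\|P_t\phi-\phi\|_{L^2(\mu)}^2\le t\int|\nabla\phi|^2d\mu\le2t$ for small $\eps$. By \eqref{law}, each of the sets $\{\phi=\pm\Lambda(1-\eta)\}$ has measure $\eta^d/2$. Each therefore contains a point where $|P_t\phi-\phi|\le2\sqrt{t/\eta^d}$. Consequently
$$\liminf_{\eps\to0}\diam(Q,\omega)\ge2\Lambda(1-\eta)-4\sqrt{t/\eta^d}.$$
Let $t\to0$ and then $\eta\to0$. The metrics $\omega/(2(d+1))$ have $\Ric\ge2(d+1)$, and the lower limit of their diameters is at least $2R$.
\end{proof}

\begin{remark*}
These metrics are far from Einstein, as \eqref{aubin} shows. We do not know the supremum of the diameter among K\"ahler--Einstein manifolds of a given dimension.
\end{remark*}

\end{document}
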